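\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\K}{\mathcal K}
\newcommand{\vol}{\operatorname{vol}}
\title{Sharp upper bounds for the eigenvalues of the Dirac operator on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}\\
We prove that consecutive positive eigenvalues of the Dirac operator satisfy $\lambda_{k+1}\le 2\lambda_k$ for every Riemannian metric on $S^2$. The constant is optimal for each $k$, and equality characterizes the round sphere. On tori we obtain sharp bounds with the constants $2$ and $3$, depending on the spin structure. We also determine the first eigenvalue of an arbitrary metric on $S^2$ in two ways: exactly, by a minimum over maps into the round sphere, and up to an absolute factor, by the Menger curvature of the conformal factor. The second description extends to every conformal class in every genus.

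\medskip
\noindent{\it Subj. Class.:} Differential geometry, spectral theory.

\section{Introduction}

Let $(M^2,g)$ be a closed, connected, oriented surface with a spin structure. The spectrum of its Dirac operator $D$ is symmetric, and all non-zero eigenvalues have even multiplicity. We therefore list the positive ones as
\[ \lambda_1,\lambda_1,\lambda_2,\lambda_2,\dots,\qquad 0<\lambda_1\le\lambda_2\le\dots \]
The unit sphere, for example, has $\lambda_1=1$ and $\lambda_2=\lambda_3=2$. Lower bounds depending on the volume go back to J.~Lott and Chr.~B\"ar: every metric on $S^2$ satisfies $\lambda_1^2\vol(S^2,g)\ge4\pi$ (see [6], [18]). Positive genus and higher eigenvalues are treated in [2], [17] and [19].

The known upper bounds require additional geometric data. These may be curvature bounds or a Lipschitz map into a sphere (see [8], [9], [24]), or an isometric immersion (see [1], [4], [7], [11]). I.~Agricola and Th.~Friedrich [1] also used uniformization and bounded $\lambda_1^2\vol(S^2,g)-4\pi$ by the Dirichlet energy of the logarithm of the conformal factor. Two questions remain. Is there an upper bound that needs no geometric data at all? And which geometric quantity really governs the size of $\lambda_1$?

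The first question is the analogue of the Payne--P\'olya--Weinberger problem on ratios of eigenvalues [22]. For the first two Dirichlet eigenvalues of a Euclidean domain it was solved by M.~Ashbaugh and R.~Benguria [5]. On a closed manifold with an arbitrary metric one would expect no such bound: finitely many simple eigenvalues can be prescribed for the Laplacian [12], and also for the Dirac operator in dimension at least three [13]. Nevertheless, on the sphere the problem has a sharp solution for all $k$ simultaneously.

\medskip
\noindent{\bf Theorem 1:} {\it For every Riemannian metric on $S^2$ and every $k\ge1$,
\[ \lambda_{k+1}\le 2\,\lambda_k . \]
Equality holds if and only if $k=1$ and the metric has constant curvature. For no $k$ can the constant $2$ be lowered.}

\medskip
\noindent{\bf Theorem 2:} {\it For every Riemannian metric on $T^2$ and every $k\ge1$,
\[ \lambda_{k+1}\le 2\,\lambda_k \ \ \mbox{(trivial spin structure)},\qquad
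   \lambda_{k+1}\le 3\,\lambda_k \ \ \mbox{(non-trivial spin structures)}. \]
In both cases equality is attained for $k=1$ by certain flat metrics.}

\medskip
Some restriction on the genus is necessary. A hyperelliptic surface of genus three has an even spin structure with two independent positive harmonic spinors, and these disappear on nearby non-hyperelliptic surfaces (see [16]). Hence $\lambda_2/\lambda_1$ is unbounded in that genus.

We turn to the second question. Let $N:M^2\to S^2$ be a smooth map into the unit sphere, and denote by $|\partial N|$ the pointwise operator norm of the complex linear part of $dN$. This function is at most the Lipschitz constant of $N$. For the Gauss map of a surface in $\R^3$ it equals the absolute value of the mean curvature. Let $0\le\nu_1\le\nu_2\le\dots$ be the eigenvalues of $D^2$ on positive half-spinors, with zero modes included.

\medskip
\noindent{\bf Theorem 3:} {\it Let $M^2$ have arbitrary genus and let $N:M^2\to S^2$ have degree $d>0$. Then
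\[ \nu_{n+1}\le\Big(1+\frac{2n}{d}\Big)\max_{M^2}|\partial N|^2,\qquad n\ge0 . \]
If $M^2$ is diffeomorphic to $S^2$, then
\[ \lambda_1=\min_{\deg N>0}\ \max_{M^2}|\partial N|
\qquad\mbox{and}\qquad \lambda_k^2\le(4k-3)\,\lambda_1^2 . \]}

Thus the method of Vafa and Witten becomes exact on $S^2$ once the antilinear part of $dN$ is discarded. The last inequality is optimal up to a factor $2$ for large $k$, since the unit sphere has $\lambda_k^2\sim2k$.

There is also an answer in terms of an explicit integral. Let $R(z_1,z_2,z_3)$ be the radius of the circle through three points of $\C$. For a measure $\mu$ on $\C$ put
\[ \K(\mu)=\sup_Q\ \frac1{\mu(Q)}\int_Q\int_Q\int_Q
   \frac{d\mu(z_1)\,d\mu(z_2)\,d\mu(z_3)}{R(z_1,z_2,z_3)^2}, \]
where $Q$ runs over all squares of positive measure. The triple integral is Melnikov's curvature of the measure $\mu|_Q$ (see [20]).

\medskip
\noindent{\bf Theorem 4:} {\it There is an absolute constant $C_0$ with the following property. If $g=\rho^2|dz|^2$ is a metric on $S^2=\C\cup\{\infty\}$ and $\mu=\rho\,dx\,dy$, then
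\[ \frac{1}{C_0\,\K(\mu)}\ \le\ \lambda_1^2\ \le\ \frac{24\pi^2}{\K(\mu)} . \]}

On a compact Riemann surface of arbitrary genus, fix finitely many holomorphic charts $z_\alpha$. Assume that their images contain the closure of the unit disc $\DD$ and that the sets $\{|z_\alpha|<1/2\}$ cover the surface. For a conformal metric $g=\rho_\alpha^2|dz_\alpha|^2$ let $\mu_\alpha$ be the restriction of $\rho_\alpha\,dx\,dy$ to $\DD$, and put $\K(g)=\max_\alpha\K(\mu_\alpha)$.

\medskip
\noindent{\bf Theorem 5:} {\it There is a constant $C$, depending only on the Riemann surface, the spin structure and the charts, such that all conformal metrics satisfy
\[ \frac1{C\,\K(g)}\le\lambda_1^2,\qquad \lambda_k^2\le\frac{C\,k}{\K(g)}\quad(k\ge1). \]
Harmonic spinors are allowed.}

\medskip
Theorems 1 and 2 are proved by testing $D$ on products of eigenspinors with a holomorphic section. For metrics of constant negative curvature, products of this kind occur in the bootstrap estimates of [15]. Theorems 1--3 use only standard facts about Riemann surfaces and elliptic operators. Theorems 4 and 5 rest on one deep result, the $T(1)$ theorem for the Cauchy transform of F.~Nazarov, S.~Treil, A.~Volberg [21] and X.~Tolsa [23]. Our contribution there is its connection with the Dirac operator and the passage to arbitrary genus. We do not obtain a numerical value for $C_0$.

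In the last section we prove the remaining sharpness statements and transfer Theorem 1 to simply connected surfaces with boundary.

\section{Universal upper bounds for a surface diffeomorphic to $S^2$ or $T^2$}

We regard the spin structure as a holomorphic square root $\Sigma$ of the canonical bundle. The spinor bundle is $\Sigma\oplus\bar\Sigma$. In a holomorphic coordinate with $g=\rho^2|dz|^2$ we identify the sections $u\,dz^{1/2}$ and $w\,d\bar z^{1/2}$ with their coefficients. Then
\[ D=\begin{pmatrix}0&D^-\\ D^+&0\end{pmatrix},\qquad
   D^+u=\frac2\rho\,\partial_{\bar z}u,\qquad D^-w=-\frac2\rho\,\partial_z w,\qquad
   \|u\|^2=\int|u|^2\rho\,dx\,dy . \]
Consider the antilinear operator $Au=\overline{D^+u}$ on sections of $\Sigma$. It satisfies
\[ A^2=-D^-D^+,\qquad \|Au\|=\|D^+u\| . \]
Hence $A$ preserves the eigenspaces of $D^-D^+$. On the eigenspace for $\lambda^2>0$, the map $A/\lambda$ is an antilinear isometry with square $-1$. This eigenspace therefore has an orthonormal basis consisting of pairs $u,\,Au/\lambda$, and the positive eigenvalues of $D^-D^+$ are $\lambda_1^2,\lambda_1^2,\lambda_2^2,\lambda_2^2,\dots$

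\medskip
\noindent{\bf Proposition 1:} {\it Let $m\ge2$ and suppose that $\Sigma^{1-m}$ has a holomorphic section $v\not\equiv0$. Then $\lambda_{k+1}\le m\lambda_k$ for all $k\ge1$.}

\medskip
\noindent{\it Proof.} We may assume $\lambda_{k+1}>\lambda_k$. Let $V$ be the sum of the eigenspaces of $D^-D^+$ with eigenvalue at most $\lambda_k^2$, including the kernel. Let $P$ be the orthogonal projection onto $V^\perp$; it commutes with $A$. Choose an orthonormal basis $(u_i)$ of $V$ consisting of a basis of the kernel and of pairs as above. Write $\ell_i^2$, with $0\le\ell_i\le\lambda_k$, for the eigenvalue of $u_i$.

For a smooth complex function $f$ we have
\[ \sum_i\|P(fu_i)\|^2=\sum_i\|fu_i\|^2-\sum_{i,j}|\langle fu_i,u_j\rangle|^2 . \]
The right-hand side does not change when $f$ is replaced by $\bar f$. Moreover, $A$ interchanges the two members of each pair, up to the factor $\pm\ell_i$. Consequently,
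\begin{equation}\label{normal}
\sum_i\|P(\bar f\,Au_i)\|^2=\sum_i\ell_i^2\,\|P(\bar f u_i)\|^2
\le\lambda_k^2\sum_i\|P(\bar fu_i)\|^2=\lambda_k^2\sum_i\|P(fu_i)\|^2 .
\end{equation}

For a multi-index $I=(i_1,\dots,i_m)$ consider
\[ \phi_I=v\,u_{i_1}\cdots u_{i_m},\qquad f_{I,r}=v\prod_{s\ne r}u_{i_s} . \]
Here $\phi_I$ is a section of $\Sigma$, while $f_{I,r}$ is a globally defined function independent of the index $i_r$. We have $\phi_I=f_{I,r}\,u_{i_r}$. Since $v$ is holomorphic, the Leibniz rule gives
\[ A\phi_I=\sum_{r=1}^m\overline{f_{I,r}}\;Au_{i_r} . \]
Put $E=(\sum_I\|P\phi_I\|^2)^{1/2}$. We use that $P\phi_I\perp V$, then the triangle inequality, and finally (\ref{normal}) with $f=f_{I,r}$:
\begin{equation}\label{chain}
\lambda_{k+1}E\le\Big(\sum_I\|PA\phi_I\|^2\Big)^{1/2}
\le\sum_{r=1}^m\Big(\sum_I\|P(\overline{f_{I,r}}\,Au_{i_r})\|^2\Big)^{1/2}
\le m\,\lambda_kE .
\end{equation}

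It remains to show that $E\ne0$. Otherwise choose a basis vector $u$ with $D^+u\not\equiv0$. Multiplication by $f=vu^{m-1}$ preserves the finite-dimensional space $V$, so $q(f)u=0$ for some non-zero polynomial $q$. Thus $f$ is locally constant on $\{u\ne0\}$, and $u$ is holomorphic on $\{u\ne0,\ v\ne0\}$. Then $D^+u$ vanishes on this set and in the interior of $\{u=0\}$. The union of the two sets is dense, so $D^+u\equiv0$, a contradiction. \hfill$\Box$

\medskip
On $S^2$ the bundle $\Sigma^{-1}$ has the holomorphic sections $v=(\alpha+\beta z)\,dz^{-1/2}$. On $T^2$ the bundle $\Sigma^{-2}$ is always trivial, and $\Sigma^{-1}$ is trivial for the trivial spin structure. This proves the inequalities in Theorems 1 and 2.

To discuss equality on $S^2$, where $D$ has no kernel, we need a property of the first eigenspinor. A statement of the same kind for planar domains appears in [3]. Let $p_0\not\equiv0$ be an eigensection for $\lambda_1^2$, and put $p_1=Ap_0/\lambda_1$ and $p=(p_0,p_1)$. Then
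\begin{equation}\label{ground}
D^+p=\lambda_1(\bar p_1,-\bar p_0).
\end{equation}

\noindent{\bf Lemma 1:} {\it On $S^2$ the pair $p$ has no zero, and $\lambda_1<\lambda_2$.}

\medskip
\noindent{\it Proof.} Suppose that $p$ vanishes at a point, which we may take to be $z=0$. Then $q=p/z$ is bounded near $0$ and smooth elsewhere, including at infinity. In the sense of distributions $D^+q=z^{-1}D^+p$. By (\ref{ground}), $|D^+q|=\lambda_1|q|$. Hence the components of $q$ belong to $H^1$ and minimize the Rayleigh quotient, so that $D^-D^+q=\lambda_1^2q$. On the other hand, for $z\ne0$,
\[ D^-D^+q=\lambda_1^2\,q+\frac2{\rho z^2}\,D^+p . \]
This forces $D^+p=0$, which is impossible.

If $\lambda_2=\lambda_1$, the eigenspace has real dimension at least $8$. The real linear map $p_0\mapsto p(0)\in\C^2$ then has a non-trivial kernel, contradicting the first part. \hfill$\Box$

\medskip
Suppose now that $\lambda_{k+1}=2\lambda_k$ on $S^2$. Then equality holds throughout (\ref{chain}), with $m=2$, for every holomorphic section $v\not\equiv0$ of $\Sigma^{-1}$.

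\medskip
\noindent{\bf Case 1:} $k\ge2$. By Lemma 1 we have $\lambda_1<\lambda_k$. Equality in (\ref{normal}) therefore gives $\bar v\,\bar u\,p_0\in V$ for all $u\in V$. Applying the map $u\mapsto\bar v\bar up_0$ twice, we see that multiplication by the function $|vp_0|^2$ preserves $V$. Since $p_0,p_1\in V$ have no common zero, this function satisfies a polynomial equation on all of $S^2$ and is constant. But $v$ has a zero. Hence $vp_0\equiv0$, a contradiction.

\medskip
\noindent{\bf Case 2:} $k=1$. Now $V$ is spanned by $p_0$ and $p_1$. The two families added in the triangle inequality have the same norm, so equality forces them to coincide:
\[ P(\bar v\,\bar p_1\,Ap_0)=P(\bar v\,\bar p_0\,Ap_1) . \]
Since $Ap_0=\lambda_1p_1$ and $Ap_1=-\lambda_1p_0$, this means $\bar v\,|p|^2\in V$. Taking $v=1$ and $v=z$, we find that $|p|^2$ and $\bar z|p|^2$ form a basis of $V$. Thus $p=|p|^2(a+b\bar z)$ with linearly independent vectors $a,b\in\C^2$, that is,
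\[ p=\frac{a+b\bar z}{|a+b\bar z|^2},\qquad
   \lambda_1\rho=\frac{2\,|\partial_{\bar z}p|}{|p|}=\frac{2\,|\det(a,b)|}{|a+b\bar z|^2} . \]
Up to a constant factor, this is the pull-back of the standard metric by a M\"obius transformation. Conversely, a round sphere has $\lambda_2=2\lambda_1$. The equality statement in Theorem 1 is proved.

\section{Upper bounds by maps into the sphere}

Let $N:M^2\to S^2$ have degree $d>0$, and let $\zeta$ be its stereographic coordinate. The vector $(1,\bar\zeta)$ spans a smooth line subbundle $L\subset M^2\times\C^2$ of degree $d$. We give $L$ the induced metric and connection. For the local unit section $e=(1,\bar\zeta)/\sqrt{1+|\zeta|^2}$, let $b$ be the component of $\frac2\rho\partial_{\bar z}e$ orthogonal to $e$. Then
\begin{equation}\label{b}
|b|=\frac{2\,|\partial_z\zeta|}{\rho\,(1+|\zeta|^2)}=|\partial N| .
\end{equation}
Put $\Lambda=\max|\partial N|$. Let $D_j^+=\frac2\rho\nabla_{\bar z}$ be the twisted operator on $\Sigma\otimes L^j$, and denote by $S_j(n)$ the sum of the $n$ lowest eigenvalues of $(D_j^+)^*D_j^+$.

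The inclusion $L\subset\C^2$ splits a section $\phi=\varphi\otimes e$ of $\Sigma\otimes L^{j+1}$ into two globally defined sections $\phi_a=e_a\varphi$ of $\Sigma\otimes L^j$, where $a=0,1$. Since $b\perp e$, we have pointwise
\[ \sum_a|\phi_a|^2=|\phi|^2,\qquad
   \sum_a|D_j^+\phi_a|^2=|D_{j+1}^+\phi|^2+|\partial N|^2|\phi|^2 . \]
Apply this to the first $n$ orthonormal eigensections $\phi^1,\dots,\phi^n$ on $\Sigma\otimes L^{j+1}$. The non-negative operator
\[ \Gamma u=\sum_{i,a}\langle u,\phi^i_a\rangle\,\phi^i_a \]
has trace $n$. By Bessel's inequality,
\[ \langle\Gamma u,u\rangle=\sum_a\sum_i|\langle\bar e_a\,u\otimes e,\phi^i\rangle|^2
   \le\sum_a\|\bar e_a\,u\otimes e\|^2=\|u\|^2 . \]
Thus $0\le\Gamma\le1$. Ky Fan's principle now gives $S_j(n)\le\sum_{i,a}\|D_j^+\phi_a^i\|^2$, that is,
\begin{equation}\label{ladder}
S_j(n)\le S_{j+1}(n)+n\Lambda^2 .
\end{equation}

Complex conjugation transforms $(D_1^+)^*$ into $-D_{-1}^+$. Hence the operators for $j=1$ and $j=-1$ have the same non-zero eigenvalues. By the Riemann--Roch theorem, the dimensions of their kernels differ by $d$. Therefore $S_1(n+d)=S_{-1}(n)$. Using (\ref{ladder}) for $j=0$ and $j=-1$, we obtain
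\[ S_0(n+d)\le S_{-1}(n)+(n+d)\Lambda^2\le S_0(n)+(2n+d)\Lambda^2 . \]
Since $S_0(n+d)-S_0(n)\ge d\,\nu_{n+1}$, the first inequality of Theorem 3 follows.

Let $M^2$ now be diffeomorphic to $S^2$, so that $\nu_{2k-1}=\lambda_k^2$. The case $n=0$ shows that $\lambda_1\le\max|\partial N|$ for every map of positive degree. By Lemma 1, the pair $p$ spans a line subbundle $L\subset M^2\times\C^2$ and thereby defines a smooth map $N$. Since $p$ is a nowhere vanishing section of $\Sigma\otimes L$ and $\deg\Sigma=-1$, this map has degree one. By (\ref{ground}), the vector $D^+p$ is orthogonal to $p$ and has length $\lambda_1|p|$. Hence (\ref{b}) gives $|\partial N|\equiv\lambda_1$, and the minimum is attained. The choice $d=1$, $n=2k-2$ yields $\lambda_k^2\le(4k-3)\lambda_1^2$. This proves Theorem 3.

\medskip
\noindent{\bf Remark:} The optimal map is the Gauss map of the surface that the first eigenspinor defines through the spinor representation [14]. Karpukhin, M\'etras and Polterovich [17] use this map to express the infimum of $\lambda_1^2\vol$ over a conformal class as an energy. Theorem 3 concerns each individual metric.

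\section{Two-sided bounds for the first eigenvalue}

\subsection{The sphere}

For a non-negative function $\rho\in L^2(\C)$ define the operator $B_\rho$ on $L^2(\C)$ by
\[ (B_\rho f)(z)=\frac1{2\pi}\int_\C\frac{\sqrt{\rho(z)\rho(w)}}{z-w}\,f(w)\,d^2w . \]
By the Hardy--Littlewood--Sobolev inequality, the Cauchy transform maps $L^{4/3}$ into $L^4$. Together with H\"older's inequality this shows that $\rho\mapsto B_\rho$ is continuous from $L^2$ to the operator norm.

If $\rho^2|dz|^2$ is a metric on $S^2$, the solution of $D^+u=w$ is
\[ u(z)=\frac1{2\pi}\int_\C\frac{\rho(\xi)\,w(\xi)}{z-\xi}\,d^2\xi . \]
Thus $B_\rho$ is unitarily equivalent to $(D^+)^{-1}$, and its singular values are $s_{2k-1}=s_{2k}=1/\lambda_k$. The densities of smooth metrics are dense among the non-negative functions in $L^2(\C)$. Consequently, every $B_\rho$ is compact, and Theorems 1 and 3 give
\begin{equation}\label{sing}
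s_{2k+1}(B_\rho)\ge\frac12\,s_{2k}(B_\rho),\qquad
s_n(B_\rho)\ge\frac{\|B_\rho\|}{\sqrt{2n-1}} .
\end{equation}

Write $c^2(\mu|_Q)$ for the triple integral in the definition of $\K(\mu)$, and $\ell(Q)$ for the side length of $Q$. We use the following form of the $T(1)$ theorem (see [21], [23]).

\medskip
{\it Let $\mu$ be a Radon measure on $\C$ with $\mu(Q)\le\ell(Q)$ and $c^2(\mu|_Q)\le\mu(Q)$ for all squares $Q$. Then the operators
\[ f\longmapsto\int_{|z-w|>\varepsilon}\frac{f(w)}{z-w}\,d\mu(w),\qquad\varepsilon>0, \]
are bounded on $L^2(\mu)$ by an absolute constant.}

\medskip
\noindent{\bf Proposition 2:} {\it Let $\rho\in L^2(\C)$ be bounded, non-negative and not zero, and put $\mu=\rho\,dx\,dy$. Then
\[ \frac{\K(\mu)}{24\pi^2}\le\|B_\rho\|^2\le C_0\,\K(\mu),\qquad
   \mu(Q)\le\ell(Q)\sqrt{\K(\mu)/3}\quad\mbox{for all squares } Q. \]}

\noindent{\it Proof.} Put $F(z)=\int_Q(z-w)^{-1}d\mu(w)$. Melnikov's identity [20] states that
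\[ \frac1{R(z_1,z_2,z_3)^2}=\sum_{\sigma\in S_3}
   \frac1{(z_{\sigma(1)}-z_{\sigma(2)})\,\overline{(z_{\sigma(1)}-z_{\sigma(3)})}} . \]
Since $\rho$ is bounded, each term is absolutely integrable over $Q^3$. Integration gives
\[ c^2(\mu|_Q)=6\int_Q|F|^2d\mu\le 6\,(2\pi)^2\,\|B_\rho\|^2\,\mu(Q), \]
which is the first inequality.

Let $z_0$ be the centre of $Q$. Symmetrizing in $z$ and $w$ and applying the Cauchy--Schwarz inequality, we obtain
\[ \frac12\,\mu(Q)^2=\int_Q(z-z_0)F(z)\,d\mu(z)\le\frac{\ell(Q)}{\sqrt2}\,\mu(Q)\sqrt{\K(\mu)/6} . \]
This is the bound for $\mu(Q)$.

The measure $\mu/\sqrt{\K(\mu)}$ therefore satisfies both hypotheses of the $T(1)$ theorem. Hence the truncated Cauchy transforms of $\mu$ have norm at most an absolute multiple of $\sqrt{\K(\mu)}$. For bounded $f$ with compact support they converge pointwise as $\varepsilon\to0$. Fatou's lemma now yields $\|B_\rho\|^2\le C_0\K(\mu)$. \hfill$\Box$

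\medskip
Since $\|B_\rho\|=1/\lambda_1$ for a metric on $S^2$, Theorem 4 follows.

\medskip
\noindent{\bf Remark:} The eigenvalue $\lambda_1$ depends continuously on $\rho\in L^2$. Arbitrarily small changes of $\rho$ in $L^2$ can make the Dirichlet energy of $\log\rho$ arbitrarily large, or the diameter and hence the hyperspherical radius arbitrarily small. The upper bounds in terms of these quantities in [1] and [8] therefore cannot be reversed up to a constant.

\subsection{Surfaces of arbitrary genus}

In this subsection $c$ and $C$ denote positive constants independent of the conformal metric $g$. Put $\kappa=\sqrt{\K(g)}$, and let $B_\alpha$ be the operator associated with the density of $\mu_\alpha$. By Proposition 2,
\begin{equation}\label{local}
c\sqrt{\K(\mu_\alpha)}\le\|B_\alpha\|\le C\sqrt{\K(\mu_\alpha)},\qquad \mu_\alpha(\DD)\le2\kappa .
\end{equation}
In particular, an integral operator from $L^2(\mu_\alpha)$ to $L^2(\mu_\beta)$ whose kernel is bounded by $\delta$ has norm at most $2\delta\kappa$.

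The operator $\bar\partial$ on $\Sigma$ does not depend on the metric. Fix a generalized inverse $G$ of it. The kernel of $G$ is smooth off the diagonal, and in each chart it equals $1/\pi(z-w)$ plus a smooth function. Indeed, the expression $(z-w)^{-1}dz^{1/2}dw^{1/2}$ changes by a holomorphic term under a change of coordinate. The local Cauchy kernels therefore patch together to an inverse modulo smoothing operators.

Put $G_gw=\frac12G(\rho w)$. Then $D^+G_gw=w$ for all $w$ in the range of $D^+$. Let $\Pi^\pm$ be the orthogonal projections onto the kernels of $D^\pm$. Both have the same rank $h$, which is independent of $g$. The operator $(1-\Pi^+)G_g(1-\Pi^-)$ has the singular values $1/\lambda_1,1/\lambda_1,1/\lambda_2,\dots$, and it differs from $G_g$ by an operator of rank at most $2h$. Consequently,
\begin{equation}\label{green}
\frac1{\lambda_1}\le\|G_g\|,\qquad \frac1{\lambda_k}\ge s_{2k-1+2h}(G_g) .
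\end{equation}
The compression of $G_g$ to $\{|z_\alpha|<1\}$ is unitarily equivalent to $B_\alpha+R_\alpha$. Here $R_\alpha$ is given, with respect to $\mu_\alpha$, by a fixed kernel that is smooth near $\bar\DD\times\bar\DD$.

To bound $\|G_g\|$, partition $M^2$ into Borel sets $E_\alpha\subset\{|z_\alpha|<1/2\}$. Consider $G_g$ on sections supported in $E_\alpha$. Over $\{|z_\alpha|<1\}$ it is given by $B_\alpha+R_\alpha$, and over the complement its kernel is bounded. Thus (\ref{local}) implies $\|G_g\|\le C\kappa$. This is the first inequality of Theorem 5.

For the second inequality choose $\alpha$ with $\K(\mu_\alpha)=\K(g)$. Cover $\DD$ by $n^2$ squares of side $2/n$. On each of them replace the kernel of $R_\alpha$ by its first-order Taylor polynomial in $z$ and $\bar z$. The resulting operator has rank at most $3n^2$, and the kernels differ by at most $C/n^2$. Hence $s_{3n^2+1}(R_\alpha)\le C\kappa/n^2$. Using (\ref{sing}) and (\ref{local}), we obtain for $j\le n^2$
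\[ s_j(G_g)\ge s_j(B_\alpha+R_\alpha)\ge s_{j+3n^2}(B_\alpha)-s_{3n^2+1}(R_\alpha)
   \ge\kappa\Big(\frac cn-\frac C{n^2}\Big) . \]
Take $n=n_0\lceil\sqrt j\,\rceil$, with a fixed integer $n_0\ge2C/c$. Then $s_j(G_g)\ge c\kappa/2n$. Together with (\ref{green}) this gives $\lambda_k^2\le Ck/\K(g)$ and completes the proof of Theorem 5.

\section{The eigenvalues of the Dirac operator on chains of spheres, flat tori and discs}

\noindent{\bf Case 1: Chains of spheres.} Fix $k$, and let $\rho_0=2/(1+|z|^2)$ be the density of the unit sphere. Let $\sigma$ be its restriction to the annulus $1/r<|z|<r$. For $t>2r^2$ put
\[ \sigma_j(z)=t^{-j}\sigma(t^{-j}z),\qquad \rho=\sigma_1+\dots+\sigma_k . \]
The supports of the $\sigma_j$ are disjoint, and the diagonal blocks of $B_\rho$ are unitarily equivalent to $B_\sigma$. For $i<j$, the squared Hilbert--Schmidt norm of an off-diagonal block is
\[ \frac1{4\pi^2}\iint\frac{\sigma_i(z)\,\sigma_j(w)}{|z-w|^2}\,d^2z\,d^2w\le C_r\,t^{i-j} . \]
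Let first $t\to\infty$ and then $r\to\infty$. The singular values of $B_\rho$ converge to those of the direct sum of $k$ copies of $B_{\rho_0}$. These begin with the value $1$, repeated $2k$ times, followed by $1/2$.

Approximating $\rho$ in $L^2$, we obtain smooth metrics on $S^2$ with $\lambda_k\to1$ and $\lambda_{k+1}\to2$. Thus the constant $2$ is optimal for each $k$, and the proof of Theorem 1 is complete. The case $k=2$, together with Lemma 1 and continuity, also shows that the set of all values of $\lambda_2/\lambda_1$ on $S^2$ is exactly the interval $(1,2]$.

\medskip
\noindent{\bf Case 2: Flat tori.} On $\C/(2\pi\mathbb Z+i\varepsilon\mathbb Z)$ consider spinors that are periodic in $y$. The operator $D^-D^+$ is the flat Laplacian, and for small $\varepsilon$ its lowest eigensections are $e^{i\xi x}$.

For the trivial spin structure we have $\xi\in\mathbb Z$, so $\lambda_1=1$ and $\lambda_2=2$. For spinors antiperiodic in $x$ we have $\xi\in\frac12+\mathbb Z$, so $\lambda_1=1/2$ and $\lambda_2=3/2$. The three non-trivial spin structures are permuted transitively by diffeomorphisms. This completes the proof of Theorem 2. We do not know whether the constant $3$ is optimal for $k\ge2$.

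\medskip
\noindent{\bf Case 3: Discs.} Let $\rho^2|dz|^2$ be a smooth metric on the closed disc $\bar\DD$. By the Riemann mapping theorem, this includes every smooth, bounded, simply connected planar domain. In our notation the infinite mass boundary condition reads $w=zu$ on $|z|=1$. It defines a self-adjoint Dirac operator on the $H^1$ spinors $(u,w)$ satisfying it (see [10]). The spectrum is symmetric, because $(u,w)\mapsto(\bar w,\bar u)$ preserves the boundary condition and anticommutes with $D$. Denote the positive eigenvalues, counted with multiplicity, by $\lambda_1\le\lambda_2\le\dots$

For $|z|>1$ put
\[ \rho(z)=|z|^{-2}\rho(1/\bar z),\qquad u(z)=z^{-1}w(1/\bar z) . \]
The extended density defines a continuous metric on $S^2$. The two definitions of $u$ agree on the unit circle precisely when the boundary condition holds. We thus obtain a bijection from the domain of the boundary problem onto the $H^1$ sections of $\Sigma$ over $S^2$, and a change of variables gives
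\[ \|u\|^2_{S^2}=\|u\|_\DD^2+\|w\|_\DD^2,\qquad
   \|D^+u\|^2_{S^2}=\|D^+u\|_\DD^2+\|D^-w\|_\DD^2 . \]
The singular values of $B_\rho$ are therefore $1/\lambda_1,1/\lambda_1,1/\lambda_2,\dots$, and (\ref{sing}) yields
\[ \lambda_{k+1}\le2\lambda_k,\qquad \lambda_k^2\le(4k-3)\lambda_1^2 \]
for every metric on the disc. The hemisphere has $\lambda_2=2\lambda_1$.

\end{document}
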